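\documentclass{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[prop]{Remark}
\newcommand{\om}{\omega}
\newcommand{\al}{\alpha}
\newcommand{\lam}{\lambda}
\newcommand{\g}{\gamma}
\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\pa}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title[Large data relaxation in the De Gregorio model]{On the Relaxation of Large Solutions of the De Gregorio Model for the 3D Euler Equations}
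\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove nonlinear inviscid damping for large data in the De Gregorio model on the circle. Call a zero of the vorticity a source if the velocity gradient is nonnegative there. Every smooth mean-zero datum with a single, simple source generates a global solution which converges exponentially fast, in $H^s$ for all $s<3/2$, to a ground state $-\lam\sin(x-x_\infty)$. Here $-\lam$ is the initial slope at the source. No smallness or symmetry is assumed, and the vorticity may change sign any number of times. Conversely, every smooth solution that converges to a ground state enters this class in finite time. In particular, the behavior conjectured by Jia, Stewart and \v Sver\'ak holds, in both time directions, for all smooth mean-zero data with exactly two zeros, both simple. The proof rests on an explicit Lyapunov functional and uses no computer assistance. We do not prove that the basin of attraction of the ground states is dense.
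\end{abstract}

\maketitle

\section{Introduction}

The vorticity $\boldsymbol\om=\nabla\times\mathbf u$ of an ideal incompressible fluid in three dimensions satisfies
\[
\boldsymbol\om_t+(\mathbf u\cdot\nabla)\boldsymbol\om=(\boldsymbol\om\cdot\nabla)\mathbf u .
\]
The right side can amplify the vorticity, while advection can carry it away from the place where it is amplified. This competition decides whether a solution breaks down, and what becomes of it if it does not. Although the equation is time reversible, solutions can relax to steady states by sending their excess to small scales. Theorems on such inviscid damping, for example \cite{BM} in two dimensions, typically start close to the final state. In this paper we prove relaxation far from equilibrium for a standard one-dimensional model of advection and stretching.

\subsection{The De Gregorio model and its long time behavior}

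The model of De Gregorio \cite{DG} is
\begin{equation}\label{eq:DG}
\om_t+u\om_x=u_x\om,\qquad u_x=H\om,
\end{equation}
where $H$ is the Hilbert transform. Without the term $u\om_x$ it is the Constantin--Lax--Majda equation \cite{CLM}. A solution of that equation blows up exactly when $\om_0$ has a zero at which $H\om_0>0$. On the real line, Chen, Hou and Huang \cite{CHH} proved that advection does not prevent blowup from smooth data. Their singularity is of expanding type, so it does not fit on a circle.

We work on $S^1=\R/2\pi\mathbb Z$, with $\int u\,dx=0$. The data belong to the space $\cC$ of smooth real functions of mean zero, which is preserved by \eqref{eq:DG}. The functions $-A\sin n(x-x_0)$, $A>0$, are steady states. Those with $n=1$ are the \emph{ground states}. The computations of Okamoto, Sakajo and Wunsch \cite{OSW} indicated that smooth solutions are global. Jia, Stewart and \v Sver\'ak \cite{JSS} conjectured, also from numerics, that a generic smooth solution converges to ground states as $t\to\pm\infty$, in $H^s$ for $s<3/2$ but not in $H^{3/2}$. They proved this for data that are $C^2$-close to a ground state. For large data, they pointed out that none of the known conserved quantities is coercive.

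\subsection{Main results}

\begin{definition}
A \emph{source} of $\om\in\cC$ is a point $x\in S^1$ with $\om(x)=0$ and $H\om(x)\ge0$. It is \emph{simple} if $\om_x(x)\neq0$.
\end{definition}

Every $\om\in\cC$ has a source, and the evolution never creates new ones (Lemma \ref{lem:source}). Our first result describes what happens once only one is left.

\begin{thm}\label{thm:main}
Suppose that $\om_0\in\cC$ has exactly one source $x_0$, and that it is simple. Then $\lam=-\om_0'(x_0)$ is positive, the solution of \eqref{eq:DG} is smooth for all $t\ge0$, and there is a ground state $\Omega=-\lam\sin(x-x_\infty)$ with the following properties.

(a) For every $s<3/2$ we have $\|\om(t)-\Omega\|_{H^s}\le Ce^{-ct}$.

(b) If $\om_0$ is not a ground state, then $c\le\|\om(t)-\Omega\|_{H^{3/2}}\le C$, and $\|\om(t)\|_{H^s}\ge ce^{ct}$ for every $s>3/2$.

The constants $c,C>0$ depend on $\om_0$ and $s$.
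\end{thm}

The second result shows that this accounts for every solution that relaxes to a ground state.

\begin{thm}\label{thm:basin}
For $\om_0\in\cC$ the following are equivalent.

(i) The solution is global and converges to a ground state in $H^s$ for some $s>1/2$.

(ii) At some time $t\ge0$ of its lifespan the solution has exactly one source, and this source is simple.

The set of such data is open in $\cC$.
\end{thm}

The formula for the final amplitude remains valid when the slope vanishes.

\begin{thm}\label{thm:deg}
Suppose that $\om_0\in\cC$ has exactly one source, and that it is not simple. Then the solution is smooth for all $t\ge0$ and $\om(t)\to0$ in $H^{-2}$ as $t\to\infty$.
\end{thm}

If $\om_0$ has exactly two zeros, then $H\om_0$ has strictly opposite signs at them, by Lemma \ref{lem:source}(a). Theorem \ref{thm:main} applied to $\om$ and to the solution $-\om(x,-t)$ gives the following.

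\begin{cor}\label{cor:two}
Let $\om_0\in\cC$ have exactly two zeros, with slopes $-A^+<0$ and $A^->0$. Then the solution exists for all $t\in\R$. As $t\to\pm\infty$ it converges exponentially fast, in $H^s$ for all $s<3/2$, to a ground state of amplitude $A^\pm$.
\end{cor}

\begin{remark}
The data of Theorem \ref{thm:main} with source at $0$ are parametrized by an arbitrary smooth positive function on $S^1$; see Remark \ref{rem:param}. They can have any number of sign changes. For example, one may add to $-\sin x$ any element of $\cC$ that is supported near $\pi$ and small in $H^1$.
\end{remark}

\begin{remark}
Theorem \ref{thm:main} shows what replaces the expanding blowup of \cite{CHH} on a large circle. Let $\om_0\in C_c^\infty(\R)$ be odd, negative on $(0,L)$ and zero on $[L,\infty)$, with $\om_0'(0)=-\lam<0$. If $L<\pi$, its periodic Hilbert transform at $x\in[L,\pi]$ is $\frac1\pi\int_0^L\frac{\om_0(y)\sin y}{\cos y-\cos x}\,dy<0$, so $0$ is the only source. By scaling, the solution on a circle of length $2\pi P>2L$ converges to $-\lam P\sin(x/P)$. Thus the growth saturates at an amplitude proportional to the length of the circle.
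\end{remark}

\begin{remark}
Theorem \ref{thm:basin} reduces the full conjecture of \cite{JSS}, for mean-zero data, to the statement that generically all sources but one disappear during the lifespan of the solution. We do not prove this statement. There are exceptional data, since a $\pi$-periodic solution always has at least two sources.
\end{remark}

The closest earlier result is the local theorem of \cite{JSS}. It contains the formula for $A^\pm$ and the threshold $s=3/2$, and Corollary \ref{cor:two} removes its smallness assumption. Lei, Liu and Ren \cite{LLR} gave another proof of local stability, allowing nonzero mean, and proved global regularity for vorticity of one sign. Chen \cite{Chen} and Hou, Qin and Song \cite{HQS} proved global regularity for large odd data with one sign on a half period, under further conditions on the zeros. The condition in \cite{HQS} is $H\om_0\le0$ at the interior zeros, which is close to our hypothesis. These large data results do not describe the limit $t\to\infty$. Instability of the steady states with $n\ge2$ is proved in \cite{GJ} for $n=2$ and in \cite{PC} for all $n\geq 2$. Some regularity of the data is needed in Theorem \ref{thm:main}, since $C^\al$ data can blow up \cite{EJ,CHH}, even arbitrarily near a ground state \cite{Chen}.

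\subsection{The method of analysis}

We do not linearize. The new ingredient is a nonnegative functional $\cL$, defined in \eqref{eq:L}, which decreases along every solution with a single simple source and vanishes only at the ground state. It is built from the square root of the holomorphic function $H\om-i\om$.

Several other ingredients come from earlier work. Bauer, Kolev and Preston \cite{BKP} found that a related model becomes an ODE along trajectories, with a nonlocal force of one sign. Our Lemma \ref{lem:ric} is the version for \eqref{eq:DG}, and the sign of this force is also used in \cite{HQS}. Its expression as a sum of squares appears, for odd data at the origin, in \cite[Section 6]{CHH}. The use of a singular weight to turn transport into damping follows \cite{JSS,LLR,CHH}, and our weight in Section \ref{sec:H1} modifies the one in \cite{LLR}. The quadratic form in Section \ref{sec:H32} is due to \cite{JSS}.

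\medskip
\noindent\textbf{Organization of the paper.}
Section \ref{sec:outline} sets out the strategy and the equations along trajectories. Section \ref{sec:lyap} proves that $\cL$ decays exponentially. Section \ref{sec:global} deduces global regularity and uniform bounds, and Section \ref{sec:conv} completes the proof of Theorem \ref{thm:main}. Theorems \ref{thm:basin} and \ref{thm:deg} are proved in Section \ref{sec:basin}. The Appendix contains three auxiliary lemmas.

\medskip
\noindent\textbf{Notations.}
We use $H\psi(x)=\frac1{2\pi}\,\mathrm{p.v.}\!\int\psi(y)\cot\frac{x-y}2\,dy$, $\Lambda=H\pa_x$ and $D_t=\pa_t+u\pa_x$. Points of $S^1$ are represented in $[-\pi,\pi]$ unless stated otherwise. A function of $z$ in the closed unit disc is regarded as a function of $x$ through $z=e^{ix}$. We set
\begin{equation}\label{eq:I}
I[\psi]=-\Lambda\psi(0)=\frac1{4\pi}\,\mathrm{p.v.}\!\int_{-\pi}^{\pi}\frac{\psi(x)-\psi(0)}{\sin^2(x/2)}\,dx,
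\qquad \vp(r)=r-1-\log r\ge0 .
\end{equation}
For sequences indexed by $k\ge1$ we write $\langle p,q\rangle_*=\sum_{k\ge1}(2k-1)p_k\bar q_k$, with norm $\|\cdot\|_*$. Positive constants $c,C$ may change from line to line. They may depend on $\om_0$, but not on time or position. We write $A\asymp B$ if $cA\le B\le CA$.

\section{Outline of the strategy in establishing relaxation}\label{sec:outline}

We use the following local theory \cite{OSW,EKW,BKP}; see also \cite[Section 2.6]{JSS}. Each $\om_0\in\cC$ generates a unique smooth solution on a maximal interval $[0,T)$. On compact subintervals it depends continuously on $\om_0$ in $C^\infty$. If $T<\infty$, then
\begin{equation}\label{eq:BKM}
\int_0^T\|\om(t)\|_{L^\infty}\,dt=\infty .
\end{equation}
Let $X(\al,t)$ be the flow of $u$ and $J=X_\al>0$. Then $\pa_t\log J=u_x\circ X$ and $\om\circ X=\om_0J$.

The proof of Theorem \ref{thm:main} has three steps. The Lyapunov functional gives exponential convergence in a weak sense. The equations along trajectories convert this into pointwise bounds for $|\om|$ and one-sided bounds for $u_x$. These bounds allow a weighted energy estimate that needs no smallness of the energy.

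\subsection{A Riccati equation along trajectories}

Since $\om$ has mean zero,
\[
F=u_x-i\om=\sum_{n\ge1}nG_nz^n
\]
is holomorphic in the disc, smooth up to the boundary, and vanishes at $z=0$. Up to a function of time, $u=\im G$, where $G=\sum G_nz^n$. The ground state $-\sin x$ corresponds to $F=z$. Define the sequence $s(z)=(s_k(z))_{k\ge1}$ and the function $Q\ge0$ by
\begin{equation}\label{eq:Q}
s_k(z)=\sum_{n\ge k}G_nz^{n-k},\qquad
2Q(x)=\|s(e^{ix})\|_*^2=\sum_{j,l\ge1}\min(j,l)^2G_j\bar G_l\,e^{i(j-l)x}.
\end{equation}

\begin{lem}\label{lem:ric}
We have
\begin{equation}\label{eq:ric}
D_tF=\tfrac12F^2-Q .
\end{equation}
\end{lem}

\begin{proof}
By \eqref{eq:DG}, the function $F_t+uF_x-\frac12F^2+Q$ is real. Its Fourier modes of nonpositive index can only come from $Q$ and from $-\frac1{2i}\bar GF_x=-\frac12\sum j^2G_j\bar G_le^{i(j-l)x}$. The terms with $j\le l$ in these two sums cancel. A real function with only positive modes is zero.
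\end{proof}

\subsection{Sources}

\begin{lem}\label{lem:source}
Let $\om_0\in\cC$, $\om_0\not\equiv0$.

(a) At each time $\om$ has a zero where $u_x>0$ and a zero where $u_x<0$.

(b) The zeros of $\om$ move with the flow and keep their slopes. A zero that is not a source never becomes one.
\end{lem}

\begin{proof}
By the open mapping theorem, the image of the open disc under $F$ is an open set containing $0$. Hence the largest real value of $F$ on the closed disc is positive, the smallest is negative, and both are attained on the circle. This proves (a). The first claim in (b) follows from $\om\circ X=\om_0J$. At a zero, \eqref{eq:ric} gives $D_tu_x\le\frac12u_x^2$, so a negative value of $u_x$ stays negative.
\end{proof}

From now until the end of Section \ref{sec:H1} we assume that $\om_0$ has exactly one source. By Lemma \ref{lem:source}, so does $\om(t)$, and $u_x>0$ there. We pass to the frame in which the source stays at $x=0$. This preserves \eqref{eq:DG} and \eqref{eq:ric}, and replaces $\int u\,dx=0$ by $u(0,t)=0$. Put
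\[
m(t)=u_x(0,t)>0,\qquad b(t)=u_{xx}(0,t),\qquad \lam=-\om_x(0,t).
\]
The number $\lam$ does not depend on time. On the circle, $F$ takes a value in $[0,\infty)$ only at $x=0$. We write $Q_0$, $\g_0$, $J_0$ for the values of $Q$, $\g$, $J$ at the source, where $\g$ is defined next.

\subsection{Derivation of the damping term}

Define $h\ge0$ and $\g>0$ by
\[
h^2=\frac{|F|-u_x}2,\qquad \g=\frac{|F|}2+\frac Q{|F|}\ge\sqrt{2Q}.
\]
Equation \eqref{eq:ric} gives $D_tu_x=u_x^2-\g|F|$ and $D_t|F|=u_x(|F|-\g)$. Therefore
\begin{equation}\label{eq:pm}
D_t(|F|\pm u_x)=(u_x\mp\g)(|F|\pm u_x),\qquad \dot m=\tfrac12m^2-Q_0=m(m-\g_0).
\end{equation}
In particular, away from the source,
\begin{equation}\label{eq:damp}
(h^{-2})_t+(uh^{-2})_x=-\g h^{-2}.
\end{equation}
The density $1/\om$ is conserved, but it is singular at every zero of $\om$. The density $h^{-2}$ is damped, and it is singular only at the source. This is why the other sign changes will play no role.

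\begin{lem}\label{lem:amp}
Consider a trajectory other than the source. If $u_x\le0$ at some time, then $u_x\le0$ afterwards. While $u_x\ge0$, the quantity $|F|^2/J$ does not increase. For $t\ge t'$,
\begin{equation}\label{eq:amp}
\frac{J(t)}{J(t')}\le\frac{|F(t')|^2}{h(t')^4}.
\end{equation}
\end{lem}

\begin{proof}
By \eqref{eq:pm}, the ratio $(|F|+u_x)/(|F|-u_x)$ decreases, which gives the first claim. The second follows from $D_t(|F|^2/J)=-2Qu_x/J$. The right side of \eqref{eq:amp} is at least $1$, and $J$ does not increase once $u_x\le0$. So we may assume that $u_x\ge0$ on $[t',t]$. Let $r=J(t)/J(t')$. Since $h^2/J$ increases and $h^2\le|F|$, we get $r^2h(t')^4\le|F(t)|^2\le r|F(t')|^2$.
\end{proof}

\section{A Lyapunov Functional for Large Data}\label{sec:lyap}

\subsection{The shape function}

For $x\in(0,2\pi)$, the function $F$ has a continuous argument with values in $(0,2\pi)$. Its limits at the two endpoints belong to $\{0,2\pi\}$. The winding number of $F$ is at least one, because $F$ vanishes at $z=0$. Hence the argument runs from $0$ to $2\pi$, and $F/z$ has no zeros in the closed disc. Let $\Phi$ be its holomorphic square root with $\Phi(1)=\sqrt m$. Then $h=\im(e^{ix/2}\Phi)$ on $[0,2\pi]$. Define
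\[
K(z)=\frac{2\sqrt m\,z\Phi(z)-m(z+1)}{z-1},\qquad f(x)=\re K(e^{ix}).
\]
The function $K$ is holomorphic, is smooth in $(z,t)$ up to the boundary, and satisfies $K(0)=m$. For $x\in[0,2\pi]$,
\begin{equation}\label{eq:K}
iK\sin\tfrac x2=\sqrt m\,e^{ix/2}\Phi-m\cos\tfrac x2,\qquad f\sin\tfrac x2=\sqrt m\,h .
\end{equation}
In particular $f>0$ away from the source. We recover $F$ from
\begin{equation}\label{eq:FK}
F=\frac mz\Big(z+\frac{z-1}{2m}(K-m)\Big)^2 .
\end{equation}

\begin{remark}\label{rem:param}
Conversely, let $f$ be any smooth positive function, let $m$ be its mean, and let $K=f+iHf$. Then \eqref{eq:FK} is holomorphic and vanishes at $z=0$. On the circle it equals $m^{-1}(m\cos\frac x2+iK\sin\frac x2)^2$. So it defines a datum whose only source is $x=0$, with slope $-f(0)$. Constant $f$ gives a ground state.
\end{remark}

We introduce
\begin{equation}\label{eq:a}
S=u_{xxx}(0)+m,\qquad a_k=\sum_{n>k}(n-k)G_n,\qquad N=\sum_{k\ge1}|a_k|^2,\qquad \cD=6\sum_{k\ge1}k|a_k|^2 .
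\end{equation}
Note that $a_0=m$, $s_k(1)=a_{k-1}-a_k$ and $s_k'(1)=a_k$.

\begin{lem}\label{lem:shape}
We have $f(0)=\lam$, so $\lam\ge0$. Moreover,
\begin{gather}
\frac1{2\pi}\int f\,dx=m,\qquad \frac1{2\pi}\,\mathrm{p.v.}\!\int f\cot\frac x2\,dx=b,\label{eq:mom}\\
2I[f]=S-\frac{m^2+b^2-\lam^2}{2m},\qquad \dot S=-2mI[f]-\cD .\label{eq:S}
\end{gather}
\end{lem}

\begin{proof}
Since $K(0)=m$ is real, $f$ has mean $m$ and $\im K=Hf$. Expanding \eqref{eq:K} at $x=0$ gives
\[
K=-iF_x-i\Big(\frac{F_{xx}}2-\frac{F_x^2}{4m}+\frac m4\Big)x+O(x^2),
\]
where the derivatives are taken at $x=0$ and $F_x=b+i\lam$. The constant term yields $f(0)=\lam$ and $Hf(0)=-b$. This proves \eqref{eq:mom}. Since $I[f]=-\pa_x\im K|_{x=0}$, the linear term yields the first identity in \eqref{eq:S}.

Differentiating \eqref{eq:ric} twice, we find
\[
D_tF_x=-i\om F_x-Q_x,\qquad D_tF_{xx}=-(u_x+i\om)F_{xx}-i\om_xF_x-Q_{xx}.
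\]
The real part at $x=0$ is $\frac d{dt}u_{xxx}(0)=-mu_{xxx}(0)-\lam^2-Q_{xx}(0)$. We add $\dot m=\frac12m^2-Q_0$ and use Lemma \ref{lem:Qxx} to obtain
\[
\dot S=-mS+\tfrac32m^2-\lam^2-(Q_{xx}+Q)(0)=-mS+\tfrac12(m^2+b^2-\lam^2)-\cD .
\]
This is the second identity in \eqref{eq:S}.
\end{proof}

\subsection{Monotonicity}

In the rest of this section the source is simple. Replacing $\om$ by $\lam^{-1}\om(x,t/\lam)$, we normalize $\lam=1$. Then $f$ is positive everywhere and $f(0)=1$. Define
\begin{align}
\cL&=m\,I\big[f^{-2}+2f-3\big]+\tfrac12b^2+\tfrac14\vp(m^2),\label{eq:L}\\
\cR&=m\g_0\,I\Big[\vp\Big(\frac{\g}{\g_0f^2}\Big)+2\vp(f)\Big].\label{eq:R}
\end{align}
The functions in brackets are nonnegative and vanish at $x=0$; note that $f^{-2}+2f-3=(f-1)^2(2f+1)f^{-2}$. Hence every term in $\cL$ and $\cR$ is nonnegative.

\begin{prop}\label{prop:mono}
On $[0,T)$ we have
\begin{equation}\label{eq:mono}
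\dot\cL\le-\tfrac14\cR-\tfrac12m\cD,\qquad \cR\ge\g_0\big((m-1)^2+b^2\big).
\end{equation}
\end{prop}

\begin{proof}
\textbf{An exact identity.}
By \eqref{eq:K}, $mf^{-2}=h^{-2}\sin^2\frac x2$. So \eqref{eq:damp} reads
\[
(mf^{-2})_t+\g\,mf^{-2}=-\big(\psi_x-\psi\cot\tfrac x2\big),\qquad \psi=u\,mf^{-2}.
\]
Since $\psi(0)=0$, Lemma \ref{lem:I}(b) gives
\begin{equation}\label{eq:d1}
\frac d{dt}\big(mI[f^{-2}]\big)=-mI[\g f^{-2}].
\end{equation}
By \eqref{eq:S} we have $2mI[f]+\frac12b^2=mS-\frac12m^2+\frac12$. Using \eqref{eq:S} again, together with $\dot m-m^2=-m\g_0$, we get
\begin{equation}\label{eq:d2}
\begin{aligned}
\frac d{dt}\Big(2mI[f]+\frac{b^2}2\Big)&=\dot m(S-m)+m\dot S\\
&=-2m\g_0I[f]-m\cD+\frac{\dot m}{2m}(b^2-1-m^2).
\end{aligned}
\end{equation}
The derivative of $\frac14\vp(m^2)$ is $\frac{\dot m}{2m}(m^2-1)$. The bracket in \eqref{eq:R} equals $\g\g_0^{-1}f^{-2}+2f-3-\log(\g/\g_0)$, and $I$ annihilates constants. Adding up, we arrive at
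\begin{equation}\label{eq:exact}
\dot\cL=-\cR-m\cD+\frac{\dot m}{2m}b^2-\Big(m\g_0I[\log\g]+\frac{\dot m}m\Big).
\end{equation}

\textbf{Estimate of the nonlocal term.}
The function $\g$ is the boundary value of
\[
\Gamma(z)=\frac12|\Phi(z)|^2+\frac12\sum_{k\ge1}(2k-1)\Big|\frac{s_k(z)}{\Phi(z)}\Big|^2 .
\]
This is a sum of squared moduli of holomorphic functions, so $\log\Gamma$ is subharmonic. It is smooth on the closed disc. At $z=1$ the radial derivatives are $\pa_r|\Phi|^2=\re F'(1)-m=1-m$ and
\[
\pa_r\|s\|_*^2=\sum_{k\ge1}(2k-1)\big(|a_{k-1}|^2-|a_k|^2-|a_{k-1}-a_k|^2\big)=m^2+2N-2Q_0=2\dot m+2N .
\]
Consequently
\[
\pa_r\Gamma(1)=\Big(\frac12-\frac{Q_0}{m^2}\Big)(1-m)+\frac{\dot m+N}m=\frac{\dot m}{m^2}+\frac Nm .
\]
Lemma \ref{lem:I}(a) now gives $m\g_0I[\log\g]\ge-\dot m/m-N$. Also $\dot m/m\le m/2\le\g_0$. Thus \eqref{eq:exact} implies
\begin{equation}\label{eq:almost}
\dot\cL\le-\cR-m\cD+N+\tfrac12\g_0b^2 .
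\end{equation}

\textbf{A lower bound for the dissipation.}
Let $P=|p(e^{ix})|^2$, where $p(z)=\frac{z+1}2-\frac{1-ib}m\cdot\frac{z-1}2$. Then $P(0)=1$ and
\[
P=\Big|\cos\frac x2-\frac{b+i}m\sin\frac x2\Big|^2,\qquad
\frac{1-P}{\sin^2(x/2)}=1-\frac{b^2+1}{m^2}+\frac{2b}m\cot\frac x2 .
\]
By \eqref{eq:mom}, $2I[(1-P)f]=m+(b^2-1)/m$. At a zero of $p$ we have $\re\frac{1+z}{1-z}=-1/m<0$, so $p$ has no zeros in the closed disc. Hence $I[\log P]=-2\re p'(1)=1/m-1$ by Lemma \ref{lem:I}(a). Since $\vp(f)=\vp(Pf)+(1-P)f+\log P$ and $I[\vp(Pf)]\ge0$, we obtain
\[
2I[\vp(f)]\ge m-2+\frac{b^2+1}m=\frac{(m-1)^2+b^2}m .
\]
This proves the second inequality in \eqref{eq:mono}.

\textbf{The remaining term.}
If $m\ge\frac13$, then $N\le\frac16\cD\le\frac12m\cD$. Let $m<\frac13$. By \eqref{eq:Q}, $\sum_{k\geq1} k|a_k-a_{k+1}|^2\le Q_0$. Therefore
\[
N=\sum_{k\ge1}k\big(|a_k|^2-|a_{k+1}|^2\big)\le2\sum_{k\ge1}k|a_k||a_k-a_{k+1}|\le2\sqrt{\frac{\cD Q_0}6}\le\frac{m\cD}2+\frac{Q_0}{3m}.
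\]
Here $Q_0/m\le\g_0$ and $(m-1)^2\ge\frac49$. So in both cases $N\le\frac12m\cD+\frac34\g_0(m-1)^2$. It follows that $N+\frac12\g_0b^2\le\frac12m\cD+\frac34\cR$, and \eqref{eq:almost} gives the first inequality in \eqref{eq:mono}.
\end{proof}

\subsection{Exponential decay}

\begin{prop}\label{prop:decay}
On $[0,T)$ we have $c\le m\le C$, $\min_xQ\ge c$ and
\begin{equation}\label{eq:decay}
\cL(t)+|m(t)-1|\le Ce^{-ct},\qquad \int_0^Te^{ct}\cD\,dt\le C .
\end{equation}
\end{prop}

\begin{proof}
Since $\cL(t)\le\cL(0)$, we have $c\le m\le C$ and $\int f^{-2}dx\le C$. The function $F/z$ has no zeros and equals $G_1$ at the origin. Also $|F|\ge h^2=m^{-1}f^2\sin^2\frac x2$. By Jensen's inequality,
\[
\log|G_1|=\frac1{2\pi}\int\log|F|\,dx\ge-\log(4m)-\log\Big(\frac1{2\pi}\int f^{-2}dx\Big)\ge-C .
\]
Since $G_1=s_1(z)-zs_2(z)$, this gives $Q\ge c$, and then $\g\ge c$, at every point.

We claim that
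\[
\g_0\Big[\vp\Big(\frac{\g}{\g_0f^2}\Big)+2\vp(f)\Big]\ge c\,(f^{-2}+2f-3).
\]
Where $f\ge\frac14$, this follows from $f^{-2}+2f-3\le C\vp(f)$. Where $f\le\frac14$, we use $\vp(r)\ge\frac r2-\log2$ and $2\vp(f)\ge\log2$, which bound the left side from below by $\frac12\g f^{-2}$. This proves the claim, so $\cR$ controls the first term of $\cL$. By \eqref{eq:mono} it controls the other two as well. Hence $\dot\cL\le-c\cL-c\cD$, and \eqref{eq:decay} follows.
\end{proof}

\section{Global Regularity and Uniform Bounds}\label{sec:global}

The functional $\cL$ gives only integral control of the solution. To obtain pointwise bounds, we compare each trajectory with the source. Set $\e(t)=\cD^{1/3}+\cD$. If $m$ is bounded, Lemma \ref{lem:Qlow} gives
\begin{equation}\label{eq:Qlow}
Q(x,t)\ge Q_0(t)-C\e(t)\,|e^{ix}-1| .
\end{equation}

\subsection{Global regularity}

The next proposition allows $\lam=0$.

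\begin{prop}\label{prop:global}
Suppose that $m$ is bounded on $[0,T)$ and $\int_0^T\e\,dt<\infty$. Then $T=\infty$. Moreover, there is $c_*>0$ such that
\begin{equation}\label{eq:near}
u_x\circ X\le m+C|\al|J_0\quad\text{and}\quad J\le3J_0\qquad\text{whenever }\ |\al|\int_0^tJ_0\,d\tau\le c_* .
\end{equation}
\end{prop}

\begin{proof}
Let $q=(u_x\circ X-m)_+$. Fix $\al_0>0$ and $t_0<T$ with $\al_0\int_0^{t_0}J_0\,d\tau\le c_*$. We make the bootstrap assumption that $\int_0^tq\,d\tau\le1$ for all $|\al|\le\al_0$, where $t\le t_0$. Then $J\le3J_0$, and so $|X|\le3|\al|J_0$. By \eqref{eq:ric} and \eqref{eq:Qlow}, at almost every time,
\[
\dot q\le\big(m+\tfrac12q\big)q+C\e|\al|J_0 .
\]
Since $q(\al,0)\le C|\al|$ and $\dot J_0=mJ_0$, Gronwall's inequality gives $q\le C|\al|J_0$, with $C$ independent of $c_*$. Thus $\int_0^tq\,d\tau\le Cc_*\le\frac12$ if $c_*$ is small. This closes the bootstrap and proves \eqref{eq:near}.

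Suppose that $T<\infty$. Then $J_0$ is bounded, and \eqref{eq:near} bounds $J$ on $[0,T)$ for all $\al$ in a neighborhood of $0$. For the other labels, \eqref{eq:amp} with $t'=0$ gives a uniform bound. So $\om$ is bounded, which contradicts \eqref{eq:BKM}.
\end{proof}

\subsection{Uniform bounds along trajectories}

We return to $\lam=1$. By \eqref{eq:decay} and H\"older's inequality, $\int_0^T\e\,dt\le C$. Hence $T=\infty$. Also $J_0\asymp e^t$. The quantity
\[
\zeta(\al,t)=|\al|J_0(t),\qquad |\al|\le\pi,
\]
increases in time and measures how far a trajectory has progressed from the source.

\begin{prop}\label{prop:unif}
There are $c_0\in(0,\frac12]$ and $\zeta_0>0$ such that, along every trajectory,
\[
|\om|\le C\min(\zeta,\zeta^{-c}),\qquad u_x\le m+C\min(\zeta,1),\qquad u_x\le-c_0\ \text{ if }\zeta\ge\zeta_0 .
\]
\end{prop}

\begin{proof}
Since $Q\ge c$, \eqref{eq:Qlow} gives $\sqrt{2Q}\ge\sqrt{2Q_0}-C\e$. Moreover $\sqrt{2Q_0}\ge|a_0-a_1|\ge m-\e$. Thus $\g\ge m-C\e$ everywhere. At $t=0$ we have $h^2\ge c\al^2$, by \eqref{eq:K}. Integrating \eqref{eq:pm}, we obtain
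\begin{equation}\label{eq:angle}
\frac{|F|}{h^2}-1=\frac{|F|+u_x}{|F|-u_x}\le\frac C{\al^2}\exp\Big(-2\int_0^t\g\,d\tau\Big)\le\frac C{\zeta^2}.
\end{equation}

Since $\int_0^tJ_0\,d\tau\le CJ_0$, there is $c_1>0$ such that \eqref{eq:near} applies while $\zeta\le c_1$. In this range $|\om|\le C\zeta$ and $u_x\le m+C\zeta$. Let $t'\ge0$ be the first time at which $\zeta\ge c_1$. At this time $|\om|\le C$ and $u_x\le C$. By \eqref{eq:amp} and \eqref{eq:angle}, $J(t)\le CJ(t')$ for all $t\ge t'$, so $|\om|\le C$. If $u_x>0$ at a time $t\ge t'$, then Lemma \ref{lem:amp} shows that $u_x>0$ on $[t',t]$ and $|F(t)|^2\le C|F(t')|^2\le C$. Hence $u_x\le C$.

By \eqref{eq:angle}, there is $C_1\ge\pi$ such that $u_x<0$ when $\zeta\ge C_1$. We also have $D_tu_x\le\frac12u_x^2-c$. So, for a small $c_0$, the bound $u_x\le-c_0$ holds one unit of time after $\zeta$ reaches $C_1$, and at all later times. Since $\pa_t\log\zeta=m\le C$, this covers the range $\zeta\ge\zeta_0$ for a suitable $\zeta_0$. In that range $D_t|\om|\le-c_0|\om|$, which gives $|\om|\le C\zeta^{-c}$.
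\end{proof}

\section{Convergence to the Ground State}\label{sec:conv}

We keep the normalization $\lam=1$ and write $\eta=\om+\sin x$ and $v=u-\sin x$.

\subsection{Convergence of the velocity}

\begin{lem}\label{lem:vel}
We have $|v(x,t)|\le Ce^{-ct}|x|$ for $|x|\le\pi$, and $\|\eta(t)\|_{L^2}\le Ce^{-ct}$.
\end{lem}

\begin{proof}
By \eqref{eq:L},
\[
\int_{f\le2}(f-1)^2dx+\int_{f>2}\frac f{x^2}\,dx\le C\cL .
\]
By \eqref{eq:K}, $x^4f^4\le C|F|^2$. Since $\om$ is bounded, $\|F\|_{L^2}\le C$. Thus
\[
\int_{f>2}f^2dx\le\Big(\int_{f>2}\frac f{x^2}\,dx\Big)^{2/3}\Big(\int x^4f^4dx\Big)^{1/3}\le C\cL^{2/3}.
\]
Hence $\|K-m\|_{L^2}=\sqrt2\,\|f-m\|_{L^2}\le Ce^{-ct}$. From \eqref{eq:FK},
\[
|F-z|\le|m-1|+C|x||K-m|+Cx^2|K-m|^2 .
\]
Integration from $0$ to $x$ gives the bound for $v$, and also $\|\eta\|_{L^1}\le Ce^{-ct}$. We interpolate with $\|\eta\|_{L^\infty}\le C$.
\end{proof}

\begin{lem}\label{lem:point}
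There is $C_0$, and for each $\delta>0$ there is $C_\delta$, such that for all sufficiently large $t$
\begin{equation}\label{eq:point}
u_x\le1+\cos x-c_0+C_0\sin^2x,\qquad \om^2\le\delta(1-\cos x)+C_\delta\sin^2x .
\end{equation}
\end{lem}

\begin{proof}
By Lemma \ref{lem:vel}, there is $t_1$ such that $u$ has the sign of $x$ for $|x|\le\frac\pi2$ and $t\ge t_1$. A trajectory that lies in this arc at a time $t\ge t_1$ has been in it since $t_1$. Along it,
\[
\frac d{dt}\log\Big|\tan\frac X2\Big|=\frac u{\sin X}=1+O(e^{-ct}).
\]
So $\zeta\asymp|x|$ for $|x|\le\frac\pi2$. Since the flow preserves order, $\zeta\ge c$ for $|x|\ge\frac\pi2$. Proposition \ref{prop:unif} now gives
\begin{equation}\label{eq:point1}
|\om|\le C|x|,\qquad u_x\le m+C|x|\qquad(|x|\le\pi,\ t\ge t_1).
\end{equation}

Fix $L>0$ and consider a trajectory within distance $e^{-L}$ of $\pi$ at time $t$. If $t$ is large, Lemma \ref{lem:vel} and Gronwall's inequality show that it was within distance $\frac\pi2$ of $\pi$ at time $t-L$. Hence $\zeta(t)\ge ce^L$, with $c$ independent of $L$. By Proposition \ref{prop:unif}, for each $\delta$ there is a neighborhood of $\pi$ on which $u_x\le-c_0$ and $\om^2\le\delta$ for large $t$. This proves \eqref{eq:point} near $\pi$. Near $0$, \eqref{eq:point1} gives $u_x\le\frac54\le1+\cos x-c_0$ and $\om^2\le C\sin^2x$. On the rest of the circle $\sin^2x$ is bounded below, so \eqref{eq:point1} suffices.
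\end{proof}

\subsection{Weighted $H^1$ estimate}\label{sec:H1}

Differentiating \eqref{eq:DG} gives $D_t\om_x=\om u_{xx}$, that is,
\[
\eta_{xt}+u\eta_{xx}=\om H\eta_x-(\eta+v)\sin x .
\]
We choose
\[
\delta=\frac{c_0^2}{256},\qquad \kappa=C_0+\frac{16C_\delta}{c_0},\qquad W=\frac{e^{\kappa\cos x}}{1-\cos x},\qquad E=\int\eta_x^2W\,dx .
\]
The energy is finite because $\eta_x(0,t)=0$. Since also $u(0,t)=0$, integration by parts produces no boundary term, and
\[
\dot E=\int\eta_x^2(uW)_x\,dx+2\int\om\,\eta_xH\eta_x\,W\,dx-2\int(\eta+v)\sin x\,\eta_xW\,dx=:E_1+E_2+E_3 .
\]
In the following estimates $t$ is large.

\textbf{The damping term.}
We have $(uW)_x/W=u_x-u\cot\frac x2-\kappa u\sin x$. Lemmas \ref{lem:vel} and \ref{lem:point} give
\[
E_1\le-\frac78c_0E-\frac{16C_\delta}{c_0}\int\sin^2x\,\eta_x^2W\,dx .
\]

\textbf{The nonlocal term.}
Let $\chi$ be the smooth positive function with $\chi^2=(\delta+C_\delta(1+\cos x))e^{\kappa\cos x}$. By \eqref{eq:point},
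\[
\om^2W\le\chi^2\le(2\delta+C_\delta\sin^2x)W .
\]
The commutator of $H$ with $\chi$ has a smooth kernel, so $\|\chi H\eta_x\|_{L^2}^2\le2\|\chi\eta_x\|_{L^2}^2+C\|\eta\|_{L^2}^2$. Therefore
\[
E_2\le\frac{c_0}8E+\frac8{c_0}\|\chi H\eta_x\|_{L^2}^2\le\frac{c_0}4E+\frac{16C_\delta}{c_0}\int\sin^2x\,\eta_x^2W\,dx+C\|\eta\|_{L^2}^2 .
\]

\textbf{The lower order term.}
Since $W\sin^2x$ is bounded, $E_3\le\frac{c_0}8E+C\|\eta+v\|_{L^2}^2$.

Adding the three estimates and using Lemma \ref{lem:vel}, we get $\dot E\le-\frac{c_0}2E+Ce^{-ct}$. Since $W\ge c$,
\begin{equation}\label{eq:H1}
\|\eta(t)\|_{H^1}\le Ce^{-ct}.
\end{equation}
In the original frame the source moves with velocity $-\frac1{2\pi}\int v\,dx=O(e^{-ct})$. So its position converges exponentially fast to a point $x_\infty$. This proves Theorem \ref{thm:main}(a) for $s\le1$.

\subsection{The critical norm}\label{sec:H32}

We now use the original frame, where $u=-\Lambda^{-1}\om$. Write $\om=\om^\flat+\om^\sharp$, where $\om^\flat$ consists of the modes $n=\pm1$, and put $u^\sharp=-\Lambda^{-1}\om^\sharp$. With $\{p,q\}=pq_x-p_xq$, equation \eqref{eq:DG} becomes
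\begin{equation}\label{eq:split}
\om_t=\{\om^\flat,\om^\sharp+u^\sharp\}-\{u^\sharp,\om^\sharp\}.
\end{equation}
Following \cite{JSS}, let $M$ be the Fourier multiplier with symbol $M_n=(|n|-1)\sqrt{|n|+1}$, and set $Y=\|M\om\|_{L^2}^2\asymp\|\om^\sharp\|_{H^{3/2}}^2$. For $n\ge2$, the $n$th Fourier coefficient of the first term in \eqref{eq:split} is
\[
i\,\frac{(n-2)^2}{n-1}\,\hat\om_1\hat\om_{n-1}+i\,\frac{n(n+2)}{n+1}\,\overline{\hat\om_1}\,\hat\om_{n+1}.
\]
Since $M_{n+1}^2\frac{(n-1)^2}n=M_n^2\frac{n(n+2)}{n+1}$, this term does not contribute to $\dot Y$.

For the second term, we commute $M$ with $u^\sharp$ and integrate $u^\sharp\pa_x(M\om^\sharp)^2$ by parts. For nonzero integers $j,l$,
\[
|M_{j+l}|+\frac{|l|}{|j|}\,|M_{j+l}-M_l|\le C\big(|j|^{3/2}+|l|^{3/2}\big).
\]
Young's convolution inequality and \eqref{eq:H1} then give
\[
|\dot Y|\le CY\sum_{n\ge2}|\hat\om_n|\le C\|\om^\sharp\|_{H^1}Y\le Ce^{-ct}Y .
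\]
Hence $Y(t)\asymp Y(0)$ for all $t\ge0$, and $Y(0)=0$ only for a ground state. Interpolation between $H^1$ and $H^{3/2}$ proves (a) for all $s<3/2$. If $Y(0)>0$ and $s>3/2$, then
\[
c\le\|\om^\sharp\|_{H^{3/2}}\le\|\om^\sharp\|_{H^1}^{\theta}\|\om^\sharp\|_{H^s}^{1-\theta},\qquad \theta=\frac{s-3/2}{s-1}.
\]
Together with \eqref{eq:H1}, this proves (b) and completes the proof of Theorem \ref{thm:main}.\qed

\section{The Basin of Attraction and Degenerate Sources}\label{sec:basin}

\begin{proof}[Proof of Theorem \ref{thm:basin}]
Theorem \ref{thm:main} shows that (ii) implies (i). Assume (i). After a translation, $\om\to-A\sin x$ uniformly and $u\to A\sin x$ in $C^1$, with $A>0$. Let $U=[-\frac12,\frac12]$. Shifting the origin of time, we may assume that for all $t\ge0$ every source lies in $U$, and that
\[
\tfrac34A\le u_x\le\tfrac54A\ \text{ on }U,\qquad \pm u(\pm\tfrac12,t)>0 .
\]
A trajectory that lies in $U$ at time $t$ has been in $U$ since time $0$. So the sets $U_t=\{\al:X(\al,t)\in U\}$ are nested compact intervals of length at most $e^{-3At/4}$, and $J(\cdot,t)\le e^{5At/4}$ on $U_t$. Each $U_t$ contains a zero of $\om_0$, by Lemma \ref{lem:source}. Hence they shrink to a zero $\al_*$.

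If $\om_0'(\al_*)=0$, then $|\om_0|\le Ce^{-3At/2}$ on $U_t$. This gives $|\om(\cdot,t)|\le Ce^{-At/4}$ on $U$, which contradicts (i). Thus $\al_*$ is a simple zero, and for large $t$ it is the only zero of $\om_0$ in $U_t$. This proves (ii).

If a function has a single, simple source, then so does every $C^2$-close element of $\cC$. Indeed, near the source the derivative does not vanish, and elsewhere $F$ stays at a positive distance from $[0,\infty)$. Continuous dependence on the data shows that (ii) defines an open set.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:deg}]
We use the frame of the source and Lemma \ref{lem:shape} with $\lam=0$. Now $f\ge0=f(0)$, so \eqref{eq:I} and \eqref{eq:mom} give $2I[f]\ge m$. By \eqref{eq:S},
\[
S\ge m,\qquad \dot S\le-m^2-\cD .
\]
Hence $m$ is bounded and $\int_0^T(m^2+\cD)\,dt<\infty$. If $T$ were finite, then $\e$ would be integrable on $[0,T)$, contrary to Proposition \ref{prop:global}. So $T=\infty$. Since $m\in L^2(0,\infty)$ and $\dot m\le\frac12m^2\le C$, we have $m\to0$.

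As $f\ge0$ has mean $m$, the Taylor coefficients of $K$ are at most $2m$ in modulus. Then \eqref{eq:FK} gives $|\hat\om_n|\le C|n|m$. Therefore $\|\om\|_{H^{-2}}\le Cm\to0$.
\end{proof}

\appendix
\section{}

\subsection{Properties of the functional $I$}

\begin{lem}\label{lem:I}
Let $\psi\in C^\infty(S^1)$ be real.

(a) If $\Psi$ is subharmonic, smooth on the closed disc, and has boundary values $\psi$, then $I[\psi]\ge-\pa_r\Psi(1)$. Equality holds if $\Psi$ is harmonic.

(b) If $\psi(0)=0$, then $I[\psi_x-\psi\cot\frac x2]=0$.
\end{lem}

\begin{proof}
The harmonic extension of $\psi$ has radial derivative $\Lambda\psi$ on the circle. It dominates $\Psi$ and agrees with it on the boundary, so $\Lambda\psi(0)\le\pa_r\Psi(1)$. This is (a).

For (b), let $g=\psi_x-\psi\cot\frac x2$. Then $g(0)=-\psi_x(0)$ and $g/\sin^2\frac x2=\pa_x(\psi/\sin^2\frac x2)$. Hence
\[
\int_\delta^{2\pi-\delta}\frac{g-g(0)}{\sin^2(x/2)}\,dx=\frac{\psi(-\delta)-\psi(\delta)}{\sin^2(\delta/2)}+4\psi_x(0)\cot\frac\delta2=O(\delta).\qedhere
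\]
\end{proof}

\subsection{Estimates of the nonlocal force}

We use the notation \eqref{eq:Q} and \eqref{eq:a}.

\begin{lem}\label{lem:Qxx}
At $x=0$ we have $Q_{xx}+Q=|F|^2-\frac12|F_x|^2+\cD$.
\end{lem}

\begin{proof}
Each term is a Hermitian form in $(G_n)$ with a real symmetric matrix. For $j\le l$, the coefficient of $G_j\bar G_l$ in $Q_{xx}+Q-|F|^2+\frac12|F_x|^2$ is
\[
\tfrac12j^2\big(1-(l-j)^2\big)-jl+\tfrac12j^2l^2=(j^3-j)\big(l-\tfrac j2\big)=6\sum_{k=1}^{j-1}k(j-k)(l-k).
\]
This is its coefficient in $\cD$.
\end{proof}

\begin{lem}\label{lem:Qlow}
If $0\le a_0=m\le m_1$, then
\[
Q(x)\ge Q(0)-C\big(\cD^{1/3}+\cD\big)|e^{ix}-1|,
\]
where $C$ depends only on $m_1$.
\end{lem}

\begin{proof}
Let $z=e^{ix}$ and $d=|z-1|\le2$. Put $a=(a_k)_{k\ge1}$ and
\[
\beta_k=(z-1)^2\sum_{j>k}a_jz^{j-k-1},\qquad A=\|a\|_*\le\sqrt\cD,\qquad B=\|\beta\|_* .
\]
Inserting $G_n=a_{n-1}-2a_n+a_{n+1}$ into \eqref{eq:Q} gives
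\begin{equation}\label{eq:taylor}
s(z)=s(1)+(z-1)a+\beta .
\end{equation}
From the recursion $\beta_k=z\beta_{k+1}+(z-1)^2a_{k+1}$ we get $\|(\beta_k-\beta_{k+1})_k\|_*\le dB+d^2A$ and
\[
\sum_{k\ge1}|\beta_k|^2=\sum_{k\ge1}k\big(|\beta_k|^2-|\beta_{k+1}|^2\big)\le2d^2\sum_{k\ge1}k|\beta_k||a_{k+1}|\le2d^2AB .
\]
Since $s_k(1)=a_{k-1}-a_k$, summation by parts yields
\[
\langle\beta,s(1)\rangle_*=m\beta_1+\sum_{k\ge1}\bar a_k\big(2\beta_{k+1}+(2k-1)(\beta_{k+1}-\beta_k)\big).
\]
Thus $|\langle\beta,s(1)\rangle_*|\le(m+2A)d\sqrt{2AB}+A(dB+d^2A)$. We also have $\|s(1)\|_*\le m+3A$ and $\|(z-1)a+\beta\|_*^2\ge\frac12B^2-d^2A^2$. Taking the squared norm of \eqref{eq:taylor}, we obtain
\[
2Q(x)-2Q(0)\ge\tfrac12B^2-Cd\big((1+A)A+(1+A)\sqrt{AB}+AB\big).
\]
By Young's inequality,
\[
Cd(1+A)\sqrt{AB}\le\tfrac14B^2+C'd^{4/3}(1+A)^{4/3}A^{2/3},\qquad CdAB\le\tfrac14B^2+C'd^2A^2 .
\]
So $Q(x)-Q(0)\ge-Cd(A^{2/3}+A^2)$, which proves the lemma.
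\end{proof}

\begin{thebibliography}{99}

\bibitem{BKP} M. Bauer, B. Kolev and S. C. Preston, Geometric investigations of a vorticity model equation, \emph{J. Differential Equations} 260 (2016).

\bibitem{BM} J. Bedrossian and N. Masmoudi, Inviscid damping and the asymptotic stability of planar shear flows in the 2D Euler equations, \emph{Publ. Math. IH\'ES} 122 (2015).

\bibitem{Chen} J. Chen, On the regularity of the De Gregorio model for the 3D Euler equations, \emph{J. Eur. Math. Soc.} 27 (2025).

\bibitem{CHH} J. Chen, T. Y. Hou and D. Huang, On the finite time blowup of the De Gregorio model for the 3D Euler equations, \emph{Comm. Pure Appl. Math.} 74 (2021); arXiv:1905.06387.

\bibitem{CLM} P. Constantin, P. D. Lax and A. Majda, A simple one-dimensional model for the three-dimensional vorticity equation, \emph{Comm. Pure Appl. Math.} 38 (1985).

\bibitem{DG} S. De Gregorio, On a one-dimensional model for the three-dimensional vorticity equation, \emph{J. Stat. Phys.} 59 (1990).

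\bibitem{EJ} T. M. Elgindi and I.-J. Jeong, On the effects of advection and vortex stretching, \emph{Arch. Ration. Mech. Anal.} 235 (2020).

\bibitem{EKW} J. Escher, B. Kolev and M. Wunsch, The geometry of a vorticity model equation, \emph{Commun. Pure Appl. Anal.} 11 (2012).

\bibitem{GJ} J. Guo and Q. Jiu, Stability and instability on the De Gregorio modification of the Constantin--Lax--Majda model, arXiv:2506.02800.

\bibitem{HQS} T. Y. Hou, X. Qin and P. Song, The periodic generalized Constantin--Lax--Majda equation II: global regularity and singularity formation, arXiv:2611.36523.

\bibitem{JSS} H. Jia, S. Stewart and V. \v Sver\'ak, On the De Gregorio modification of the Constantin--Lax--Majda model, \emph{Arch. Ration. Mech. Anal.} 231 (2019); arXiv:1710.02737.

\bibitem{LLR} Z. Lei, J. Liu and X. Ren, On the Constantin--Lax--Majda model with convection, \emph{Comm. Math. Phys.} 375 (2020).

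\bibitem{OSW} H. Okamoto, T. Sakajo and M. Wunsch, On a generalization of the Constantin--Lax--Majda equation, \emph{Nonlinearity} 21 (2008).

\bibitem{PC} M. M. G. Pascual-Caballo, On the instability of De Gregorio excited states, arXiv:2610.03287.

\end{thebibliography}

\end{document}
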